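\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Thintro}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\og}{\overline{\gamma}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

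\title[Coefficients of products of random matrices]{Growth of the coefficients of a product of independent random matrices without algebraic assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\og_n$ be a product of $n$ independent invertible real or complex matrices with common law $\nu$. P\'eneau proved that the coefficients of $\og_n$ satisfy the strong law of large numbers when $\nu$ is strongly irreducible, proximal and has a finite first moment. We keep the first moment and remove both algebraic assumptions. For every such $\nu$, we show that the exponential size of a coefficient is almost surely given by a non-random formula in the projection of the walk to a virtually nilpotent quotient of the Zariski closure.

We obtain the strong law for reducible products whose top Lyapunov exponent is simple. We also show that, on a connected algebraic group, the strong law holds for all non-zero polynomials and all Zariski dense measures with a finite first moment if and only if the group is perfect.

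The proofs use no contraction on the projective space and no Diophantine condition. They rest on a non-concentration estimate, valid without moment assumption, which we derive from Gromov's theorem at one scale and the arithmetic Nullstellensatz.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and main results}

Let $E=\CC^d$ with its Hermitian norm. Real matrices are regarded as complex ones. For $g\in\GL(E)$, we set
\[
N(g):=\log\max\{\|g\|,\|g^{-1}\|\}.
\]
This function is non-negative and sub-additive. We fix a probability measure $\nu$ on $\GL(E)$ and a sequence $(\gamma_n)_{n\ge0}\sim\nu^{\otimes\NN}$, and we put $\og_n:=\gamma_0\cdots\gamma_{n-1}$. We say that $\nu$ has a finite first moment if $\EE N(\gamma_0)<+\infty$. In that case $\lambda_1\ge\dots\ge\lambda_d$ denote its Lyapunov exponents. A \emph{coefficient} is a function $g\mapsto fgv$, with $f\in E^*$ and $v\in E$.

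P\'eneau \cite[Theorem~1]{Pen} proved that, for a strongly irreducible and proximal measure on $\GL(\RR^d)$ with a finite first moment, every entry of $\og_n$ almost surely has modulus $e^{n\lambda_1+o(n)}$. He proved the analogous law for the spectral radius with no algebraic assumption at all. For the coefficients, he observed that some assumption is needed: a random walk on the circle can be recurrent, and then a coefficient vanishes infinitely often.

We show that all failures of the strong law come from a virtually nilpotent quotient. Let $G\subset\GL(E)$ be the Zariski closure of the semi-group generated by the support of $\nu$. It is a complex algebraic group, and we write $G^0$ for its identity component. For a group $H$, we set $\cC^1H:=H$ and $\cC^{j+1}H:=[\cC^jH,H]$. The groups $\cC^jG^0$ are closed and connected, so they are all equal from some index $c_0\ge1$ on. We define
\[
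R:=\cC^{c_0}G^0,\qquad \pi:G\to G/R .
\]
Thus $G^0/R$ is the largest nilpotent quotient of $G^0$. A \emph{regular function} on a linear algebraic group is a polynomial in the entries of $g$ and $g^{-1}$.

\begin{Thintro}[Growth of the coefficients]\label{th:growth}
Let $\nu$ be any probability measure on $\GL(E)$ with a finite first moment. Let $f\in E^*\setminus\{0\}$ and $v\in E\setminus\{0\}$. There exist non-random numbers $\beta_1,\dots,\beta_s>0$ and non-random regular functions $\phi_1,\dots,\phi_s$ on $G/R$ such that, almost surely,
\[
\lim_{n\to+\infty}\Big(|f\og_nv|^{1/n}-\max_{1\le j\le s}\beta_j\,\big|\phi_j(\pi(\og_n))\big|^{1/n}\Big)=0 .
\]
\end{Thintro}

For instance, if $G^0$ is perfect (that is, $G^0=[G^0,G^0]$), then $G/R$ is finite. Each coefficient then has an almost sure exponent, possibly $-\infty$, along the visits of the walk to any given component of $G$.

To state the strong law, we discard the part of $E$ that the coefficient does not see. Let $V$ be the span of $Gv$ and let
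\[
E_{f,v}:=V/\{z\in V\mid fgz=0\text{ for all }g\in G\}.
\]
This is a representation of $G$. It is non-zero exactly when the coefficient does not vanish identically on $G$. We write $\lambda_{f,v}$ for the top Lyapunov exponent of $\nu$ on $E_{f,v}$. Finally, let $\cA\subset\End(E)$ be the linear span of $R$. It is a unital algebra, normalized by $G$.

\begin{Thintro}[Strong law without irreducibility]\label{th:lln}
Let $\nu$ have a finite first moment and let $f,v$ be such that $E_{f,v}\ne\{0\}$. Assume that one of the following holds:
\begin{enumerate}
\item\label{lln:simple} the top Lyapunov exponent of $\nu$ on $E_{f,v}$ is simple;
\item\label{lln:perfect} the spaces $\cA v$ and $f\cA$ are $G$-invariant, which is automatic when $G$ is connected and perfect.
\end{enumerate}
Then, almost surely,
\[
\lim_{n\to+\infty}\frac{\log|f\og_nv|}{n}=\lambda_{f,v}.
\]
\end{Thintro}

If a real measure is strongly irreducible and proximal, then $\lambda_1>\lambda_2$ by \cite{GR}, and $E_{f,v}=E$ for all non-zero real $f,v$. So case \eqref{lln:simple} contains P\'eneau's law for the coefficients. More generally, the Lyapunov spectrum of $E_{f,v}$ is part of that of $E$. Hence, as soon as $\lambda_1>\lambda_2$, each coefficient either has almost sure exponent $\lambda_1$, or is almost surely at most $e^{n\lambda_2+o(n)}$.

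Case \eqref{lln:perfect} needs no gap between the exponents, and it allows compact factors and a unipotent radical. It yields the following classification.

\begin{Cor}[Groups on which the strong law always holds]\label{cor:perfect}
Let $H$ be a connected complex linear algebraic group. The following are equivalent:
\begin{enumerate}
\item The group $H$ is perfect.
\item For every $\nu$ with a finite first moment and with Zariski closure $H$, and every regular function $P\ne0$ on $H$, the sequence $\frac1n\log|P(\og_n)|$ converges almost surely.
\end{enumerate}
\end{Cor}

\begin{proof}
A regular function is a coefficient of the finite-dimensional representation spanned by its translates. The image of $\nu$ in this representation has a finite first moment, by \eqref{poly} below. A quotient of a connected perfect group is connected and perfect. So Theorem~\ref{th:lln} gives the direct implication.

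If $H$ is not perfect, there is a surjective morphism $\chi$ from $H$ to $(\CC,+)$ or to $\CC^\times$. Choose $g$ with $\chi(g)=2$ and a finite set $S$ that generates a Zariski dense subgroup of $\ker\chi$. The uniform measure on $S\cup\{g,g^{-1}\}$ has Zariski closure $H$. We have $\chi(\og_n)=\chi(g^{W_n})$, where $(W_n)$ is a symmetric walk on $\ZZ$ with steps in $\{-1,0,1\}$. It visits $0$ and $1$ infinitely often. For $P:=\chi-\chi(\mathrm{Id})$, both $-\infty$ and $0$ are therefore almost surely limit points of $\frac1n\log|P(\og_n)|$.
\end{proof}

The next paragraphs state the estimates behind these results. Section~\ref{sec:algebra} is deterministic and contains the algebraic input. Sections~\ref{sec:return} and~\ref{sec:small} prove the non-concentration estimates. Theorems~\ref{th:growth} and~\ref{th:lln} are proved in Section~\ref{sec:limit}. Ultrametric fields are not treated.

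\subsection{Non-concentration without moment assumptions}

For $f\in E^*$ and $z\in E$, we set
\[
\Psi(f,z):=\sup\{|fXz|\mid X\in\cA,\ \|X\|\le1\}.
\]
For $L>0$, let $\nu_L$ be the restriction of $\nu$ to $\{N\le L\}$. We do not normalize it, so its mass is at most $1$. The following estimate says that $|fgv|$ is rarely much smaller than $\Psi(f,gv)$.

\begin{Th}[Small values of a coefficient]\label{th:small}
Let $\nu$ be any probability measure on $\GL(E)$. There is a constant $A$, depending only on $G$, with the following property. For all $B,M>0$, there exists $k_0$ such that for all integers $k\ge k_0$, all $L\ge k$, all $t\ge k^{A+1}L$, all $f\in E^*$ and all $v\in E$,
\[
\nu_L^{*k}\Big\{g\ \Big|\ \Psi(f,gv)>e^{t}\big(|fgv|+e^{-Mt}\|f\|\|gv\|\big)\Big\}\le k^{-B}.
\]
\end{Th}

It is essential for us that $A$ does not depend on $B$.

\subsection{Almost sure comparison under a moment assumption}

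We define a semi-norm on $\End(E)$ by
\[
\|g\|_{f,v}:=\sup\{|fXgYv|\mid X,Y\in\cA,\ \|X\|\le1,\ \|Y\|\le1\}.
\]
It satisfies
\begin{equation}\label{seminorm}
|fgv|\le\|g\|_{f,v}\le\|f\|\|g\|\|v\|,\qquad \|rgr'\|_{f,v}\le\|r\|\|r'\|\|g\|_{f,v}\quad(r,r'\in R).
\end{equation}
Along the random walk, the first inequality can almost be reversed.

\begin{Th}[Comparison with the semi-norm]\label{th:compare}
Let $p>0$ and assume that $\EE(N(\gamma_0)^p)<+\infty$. Let $f\in E^*$ and $v\in E$. Almost surely, for all $\eps,M>0$ and all large enough $n$,
\[
|f\og_nv|\ge e^{-\eps n^{1/p}}\|\og_n\|_{f,v}-e^{-Mn^{1/p}}\|\og_n\|.
\]
\end{Th}

\begin{Cor}[Coefficients and norm]\label{cor:rate}
Let $p>0$ and assume that $\EE(N(\gamma_0)^p)<+\infty$. Assume that $E_{f,v}\ne\{0\}$ and that $\cA v$ and $f\cA$ are $G$-invariant. Then, almost surely,
\[
\log|f\og_nv|=\log\|\og_n\|_{\End(E_{f,v})}+o(n^{1/p}).
\]
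\end{Cor}

\begin{proof}
We replace $\nu$ by its image in $\GL(E_{f,v})$. This replaces $G$ and $R$ by their images and preserves the coefficient. It also preserves the moment assumption, by \eqref{poly}. Now $\cA v=E$ and $f\cA=E^*$, so $\|\cdot\|_{f,v}$ is a norm on $\End(E)$. We apply Theorem~\ref{th:compare} with $M=\eps+1$.
\end{proof}

For $p=1$, Corollary~\ref{cor:rate} and the Furstenberg--Kesten theorem \cite{FK} give case \eqref{lln:perfect} of Theorem~\ref{th:lln}.

\subsection{Two toy models}

Let $(\eps_n)$ be independent uniform signs. Take $\gamma_n=\left(\begin{smallmatrix}\zeta&\eps_n\\0&1\end{smallmatrix}\right)$ with $|\zeta|=1$. The upper right entry of $\og_n$ is $\sum_{j<n}\eps_j\zeta^j$, and both Lyapunov exponents vanish. For $\zeta=1$, the group $R$ is trivial and this entry vanishes infinitely often. If $\zeta$ is not a root of unity, then $R$ is the group of translations and case \eqref{lln:perfect} of Theorem~\ref{th:lln} applies. The entry then has modulus $e^{o(n)}$ almost surely, however well $\zeta$ is approximated by roots of unity.

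The second model shows why there is a maximum in Theorem~\ref{th:growth}. Let $(h_n)$ and $(h'_n)$ be i.i.d.\ sequences in $\SL_2(\CC)$, independent of each other and of the signs. Assume that their laws are symmetric, finitely supported and Zariski dense, with top exponents $\lambda>\lambda'$. Let $\gamma_n=\diag(2^{\eps_n}h_n,h_n,h'_n)$ and $W_n=\sum_{j<n}\eps_j$. Consider the coefficient
\[
f\og_nv=(2^{W_n}-1)(\overline h_n)_{1,1}+(\overline{h'}_n)_{1,1}.
\]
Here $R\simeq\SL_2\times\SL_2$, and $\|\og_n\|_{f,v}$ is comparable to $\max\{|2^{W_n}-1|\,\|\overline h_n\|,\|\overline{h'}_n\|\}$. By Theorem~\ref{th:compare}, the coefficient has exponent $\lambda'$ along the zeros of $(W_n)$ and exponent $\lambda$ along the other times.

\subsection{Background}

For strongly irreducible and proximal measures, the strong law for the coefficients goes back to Guivarc'h and Raugi \cite{GR} under an exponential moment. Xiao, Grama and Liu \cite{XGL} obtained it under a second moment, using the work of Benoist and Quint \cite{BQ}. P\'eneau \cite{Pen} reached the first moment with a pivoting technique.

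Without irreducibility, the growth of a vector is described by Furstenberg and Kifer \cite{FKi}. When $\lambda_1>\lambda_2$, Aoun and Guivarc'h \cite{AG} study the stationary measure and prove its regularity under an exponential moment. With the same gap and an exponential moment, Barrientos and Malicet \cite{BM} prove finer limit theorems for vectors and norms. In case \eqref{lln:simple} of Theorem~\ref{th:lln}, the point is that a first moment is enough for the coefficients.

A lower bound on a coefficient says that the walk avoids a neighbourhood of a hypersurface. For semisimple groups, the avoidance of subvarieties was studied by Aoun \cite{Aou}, and Becker and Breuillard \cite{BB} obtained uniform exponential bounds. He and de Saxc\'e \cite{HS} treat neighbourhoods for integer matrices with semisimple Zariski closure. Where they apply, these works give a faster decay than Theorem~\ref{th:small}. Our estimate holds for every group and every measure.

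\subsection{About the method}

Several ideas are borrowed. The effective Nullstellensatz was used by Breuillard \cite{Bre} to turn a uniform algebraic statement into a metric one at a very small scale. See also \cite{BdS} and the introduction of \cite{BB}. Our uniform statement comes from the version of Gromov's theorem proved by Breuillard, Green and Tao \cite{BGT}. We measure almost invariance by matchings, as Schneider and Thom \cite{ST} do for topological groups. We pass from isoperimetry to decay by the induction of Lov\'asz and Simonovits \cite{LS}. The use of the Cauchy--Schwarz inequality in Section~\ref{sec:small} is the decoupling argument of Littlewood--Offord theory \cite{CTV}.

We apply these tools to Hermitian norms, where one would usually work with subspaces. This keeps track of a coefficient even when it is exponentially smaller than the norm of the matrix, as it is in the second toy model.

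\section{Polynomial growth and the span of the relators}\label{sec:algebra}

\subsection{Notation and quoted results}

We use \cite{Bor} for standard facts on algebraic groups. In particular, if $\Gamma$ is Zariski dense in $H$, then $\cC^j\Gamma$ is Zariski dense in $\cC^jH$. The commutator group of two closed subgroups, one of which is connected, is closed and connected. If $\psi$ is a regular map from an algebraic subgroup of $\GL(E)$ to a normed space of finite dimension, then
\begin{equation}\label{poly}
\log^+\|\psi(g)\|\le C_\psi(1+N(g)).
\end{equation}

Every complex linear algebraic group has a finitely generated Zariski dense subgroup. Indeed, its identity component is generated by finitely many connected subgroups of dimension one, and each of them has a dense cyclic subgroup. We fix $m\ge1$ and $S_0\in G^m$ generating a Zariski dense subgroup of $G$, and we set
\[
A:=(2m+1)d^2+1\ge4,\qquad D:=d^4 .
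\]
Let $\FF$ be the free group on $m$ letters and let $\cB_\ell\subset\FF$ be the ball of radius $\ell$. For $S\in\GL(E)^m$, we write $w\mapsto w(S)$ for the evaluation morphism. We write $\Ad(g)$ for the conjugation by $g$ on $\End(E)$.

The following remark will be used several times. Let $\FF$ act linearly on a space of dimension $n$, and let $W$ be a subset of that space. The spans of the sets $\cB_jW$ increase strictly until they become invariant. So $\cB_nW$ and $\FF W$ have the same span. In the same way, the unital algebra generated by a subset of $\End(E)$ is spanned by the products of at most $d^2$ of its elements.

We quote two theorems.

\begin{Th}[Breuillard--Green--Tao {\cite[Corollary~11.2]{BGT}}]\label{th:bgt}
For all $K\ge1$, there exists an integer $K'$ with the following property. Let $\Gamma$ be generated by a finite symmetric set $\Sigma$ containing the identity. Let $F\supset\Sigma^{K'}$ be a finite set with $\#F^2\le K\#F$. Then $\Gamma$ has a subgroup $\Gamma_1$ of index at most $K'$, and $\Gamma_1$ has a finite normal subgroup with nilpotent quotient of step at most $K'$.
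\end{Th}

The height of an integer polynomial is the logarithm of the largest modulus of its coefficients.

\begin{Th}[Krick--Pardo--Sombra {\cite[Theorem~1]{KPS}}]\label{th:kps}
Let $P_1,\dots,P_s\in\ZZ[x_1,\dots,x_n]$ have degree at most $\delta$, height at most $h$, and no common zero in $\CC^n$. Then $\sum_iQ_iP_i$ is a non-zero integer for some integer polynomials $Q_i$ of degree at most $4n\delta^n$ and of height at most
\[
4n(n+1)\delta^n\big(h+\log s+(n+7)\log(n+1)\,\delta\big).
\]
\end{Th}

\subsection{An exact statement}

\begin{Lem}[Closure of the relators]\label{lem:exact}
For all $b>0$, there exist integers $I,c,\ell_0$ with the following property. Let $\cN$ be a normal subgroup of $\FF$. Assume that, for some $\ell\ge\ell_0$, the image of $\cB_\ell$ in $\FF/\cN$ has at most $\ell^b$ elements. Then for all $S\in\GL(E)^m$, there is a subgroup $\FF'\subset\FF$ of index at most $I$ such that $(\cC^c\FF')(S)$ lies in the Zariski closure of $\cN(S)$.
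\end{Lem}

\begin{proof}
For $\ell$ large, one can double the radius $\lceil\sqrt\ell\rceil$ at least $\frac13\log_2\ell$ times without exceeding $\ell$. One of these doublings multiplies the size of the ball of $\FF/\cN$ by at most $8^b$. By Theorem~\ref{th:bgt}, there is a subgroup $\FF''\supset\cN$ such that $\cC^c\FF''$ has finite image in $\FF/\cN$. Here $c\ge2$ and the bound on the index of $\FF''$ depend only on $b$.

Let $H$ and $K$ be the Zariski closures of $\FF''(S)$ and $\cN(S)$. Then $\cC^cH$ lies in finitely many cosets of $K$. There is a finite subgroup $P\subset H$ with $H=PH^0$, by \cite[Lemme~5.11]{BS}. By Jordan's theorem, $P$ has an abelian subgroup $P_1$ whose index is bounded in terms of $d$. Set $H_1:=P_1H^0$.

The quotient $H_1/[H^0,H_1]$ is generated by an abelian subgroup and a central one, so it is abelian. Hence $\cC^2H_1=[H^0,H_1]$ is connected, and so is $\cC^cH_1$. This connected group lies in finitely many cosets of $K$, so it lies in $K$. We take $\FF':=\{w\in\FF''\mid w(S)\in H_1\}$.
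\end{proof}

\subsection{A quantitative statement}

Given a norm $q$ on $E$, we write $\|\cdot\|_q$ for the associated operator norm and we set
\begin{align*}
N_q(g)&:=\log\max\{\|g\|_q,\|g^{-1}\|_q\},\\
\Delta(q)&:=\log\sup\{\|X\|_q\mid X\in\cA,\ \|X\|\le1\}.
\end{align*}
The number $\Delta(q)$ measures how much the bounded elements of $R$ distort $q$.

\begin{Prop}[The relators control $\cA$]\label{prop:relators}
For all $b>0$, there is a non-empty Zariski open set $\mathcal O\subset G^m$ such that every compact subset of $\mathcal O$ admits a constant $C$ with the following properties, for all $S$ in that subset.
\begin{enumerate}
\item\label{rel:ad} For all $g\in G$, one can write $\Ad(g)=\sum_{u\in\cB_D}c_u\Ad(u(S))$ with $\sum_u|c_u|\le Ce^{2N(g)}$.
\item\label{rel:delta} Let $\ell\ge C$. Let $\cH\subset\cB_{2\ell}$ be a symmetric set, with normal closure $\cN$, such that the image of $\cB_\ell$ in $\FF/\cN$ has at most $\ell^b$ elements. Let $q$ be a norm on $E$ and let $\theta\ge0$ be such that
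\begin{equation}\label{conj-bound}
\forall h\in\cH,\ \forall g\in G,\quad\|g\,h(S)\,g^{-1}\|_q\le e^{\theta+2N(g)}.
\end{equation}
Then $\Delta(q)\le C(\theta+\ell^A)$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{The open set.} Let $I,c,\ell_0$ be given by Lemma~\ref{lem:exact}. Let $\FF_0$ be the intersection of all subgroups of $\FF$ of index at most $\max\{I,[G:G^0]\}$. It is normal and of finite index, so it has a finite generating set $\mathcal U$. For all $S\in G^m$, we have $\FF_0(S)\subset G^0$, hence
\begin{equation}\label{in-R}
(\cC^{c_0}\FF_0)(S)\subset R.
\end{equation}
The group $\FF_0(S_0)$ is Zariski dense in $G^0$, so $(\cC^{c+c_0}\FF_0)(S_0)$ is Zariski dense in $R$. We can therefore choose a finite set $\mathcal W\subset\cC^{c+c_0}\FF_0$ such that $\mathcal W(S_0)$ spans $\cA$.

Let $\mathcal O$ be the set of $S\in G^m$ such that $\mathcal W(S)$ spans $\cA$ and $\Ad(\cB_D(S))$ has the same span as $\Ad(G)$. By \eqref{in-R}, these are conditions of maximal rank, so $\mathcal O$ is Zariski open. It contains $S_0$. We fix a compact subset of $\mathcal O$. Below, $C$ denotes constants that depend only on $G$, on $b$ and on this subset. Point \eqref{rel:ad} follows from compactness and from $\|\Ad(g)\|\le e^{2N(g)}$.

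\emph{Moving the relators into $R$.} Let $\cH$ and $\cN$ be as in \eqref{rel:delta}, with $\ell\ge\ell_0$. Set $\cN_0:=\cN$, $\cH_0:=\cH$ and
\[
\cN_{j+1}:=[\cN_j,\FF_0],\qquad\cH_{j+1}:=\{[h,u]\mid h\in\cH_j,\ u\in\mathcal U\}.
\]
By induction, $\cN_j$ is the normal closure of $\cH_j$. Indeed, modulo the normal closure of $\cH_{j+1}$, the centralizer of $\FF_0$ is a normal subgroup that contains $\cH_j$, so it contains $\cN_j$. Moreover $\cN_j\subset\cC^j\FF_0$ for $j\ge1$.

Let $\Omega\subset\cN_{c_0}$ be the set of products of at most $d^2$ elements $uhu^{-1}$, with $u\in\cB_{d^2}$ and $h\in\cH_{c_0}^{\pm1}$. The empty product is included. Each $\omega\in\Omega$ is a product of at most $C$ conjugates of elements of $\cH$ by words of length at most $C$. Therefore $\Omega\subset\cB_{C\ell}$ and $\#\Omega\le e^{C\ell}$. By \eqref{in-R} and \eqref{conj-bound},
\begin{equation}\label{omega-bound}
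\forall\omega\in\Omega,\quad\omega(S)\in\cA\quad\text{and}\quad\|\omega(S)\|_q\le e^{C(\theta+1)}.
\end{equation}

Now let $S'\in\GL(E)^m$ be arbitrary. By the remark on spans made above, $\Omega(S')$ has the same span as $\cN_{c_0}(S')$. By Lemma~\ref{lem:exact}, the Zariski closure of $\cN(S')$ contains $(\cC^c\FF_0)(S')$. Taking commutators with $\FF_0(S')$ repeatedly, we see that the Zariski closure of $\cN_{c_0}(S')$ contains $(\cC^{c+c_0}\FF_0)(S')$. Linear subspaces are Zariski closed, so
\begin{equation}\label{span}
\forall S'\in\GL(E)^m,\quad\mathcal W(S')\subset\operatorname{span}\Omega(S').
\end{equation}

\emph{The Nullstellensatz.} Fix $w\in\mathcal W$. We take as unknowns the entries of $2m$ matrices $x_i,x'_i$ and the coordinates of a linear form $\xi$ on $\End(E)$. There are $A-1$ unknowns. We evaluate reduced words by substituting $x_i$ for the $i$-th letter and $x'_i$ for its inverse. By \eqref{span}, the system
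\[
x_ix'_i-\mathrm{Id}=0\quad(1\le i\le m),\qquad\xi(w)-1=0,\qquad\xi(\omega)=0\quad(\omega\in\Omega)
\]
has no complex solution. It consists of at most $e^{C\ell}$ integer polynomials, of degree and height at most $C\ell$. The polynomials $Q_i$ given by Theorem~\ref{th:kps} have modulus at most $e^{C\ell^A}$ at any point of norm at most $C$. Since a non-zero integer has modulus at least $1$, one of the polynomials of the system has modulus at least $e^{-C\ell^A}$ at such a point.

Let $\xi$ be a linear form of norm $1$ on $\cA$, extended to $\End(E)$ with the same norm. By compactness, $|\xi(w(S))|\ge1/C$ for some $w\in\mathcal W$. We evaluate the corresponding system at the matrices of $S$, their inverses and the form $\xi/\xi(w(S))$. The first two groups of equations hold there. Hence
\[
\max_{\omega\in\Omega}|\xi(\omega(S))|\ge e^{-C\ell^A}.
\]
This holds for every $\xi$ of norm $1$ on $\cA$, and $\Omega(S)\subset\cA$. By the Hahn--Banach theorem, every $X\in\cA$ with $\|X\|\le1$ is a sum $\sum_\omega c_\omega\,\omega(S)$ with $\sum_\omega|c_\omega|\le e^{C\ell^A}$. We conclude with \eqref{omega-bound}.
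\end{proof}

\section{Matchings and decay of the return probability}\label{sec:return}

In this section we prove that a norm which is strongly distorted by $R$ is rarely preserved by the walk.

\begin{Th}[Super-polynomial decay]\label{th:return}
For all $B>0$, there exists $k_0$ such that the following holds for all $k\ge k_0$, $L\ge k$ and $t\ge k^AL$. If $q$ is a Hermitian norm with $\Delta(q)\ge2dt$, and if $y\in G$ satisfies $N(y)\le kL$, then
\[
\nu_L^{*k}\{g\mid N_q(gy^{-1})\le t\}\le k^{-B}.
\]
\end{Th}

Given $k$ and $L$, we write $T:=4kL+\log d$ throughout the section.

\subsection{Flattening a norm}

Each step of the proof triples the radius of some balls for $N_q$. The next lemma brings the radius back to its initial value, at the price of a small change of $q$.

\begin{Lem}[Flattening]\label{lem:flat}
Let $q$ be a Hermitian norm and let $s\ge0$. There is a Hermitian norm $q'$ such that $\Delta(q')\ge\Delta(q)-(d-1)s$ and
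\[
\forall X\in\End(E),\quad\|X\|_{q'}\le d\max\{\|X\|,\,e^{-s}\|X\|_q\}.
\]
\end{Lem}

\begin{proof}
In a suitable orthonormal basis, $q(z)^2=\sum\sigma_i^2|z_i|^2$ with $\sigma_1\ge\dots\ge\sigma_d>0$. We define $q'$ by the weights $\sigma'_d:=\sigma_d$ and $\sigma'_i/\sigma'_{i+1}:=\max\{1,e^{-s}\sigma_i/\sigma_{i+1}\}$. Then $e^{-(d-1)s}q\le q'\le q$, which gives the bound on $\Delta(q')$.

We have $\|X\|_{q'}\le d\max_{i,j}|X_{ij}|\sigma'_i/\sigma'_j$. If $\sigma'_i\le\sigma'_j$, the term of index $(i,j)$ is at most $\|X\|$. Otherwise $i<j$, and one of the consecutive ratios between $i$ and $j$ has been divided by exactly $e^s$. None of them has increased. So the term is at most $e^{-s}|X_{ij}|\sigma_i/\sigma_j\le e^{-s}\|X\|_q$.
\end{proof}

\subsection{An isoperimetric inequality}

Let $q$ be a norm and let $y_1,\dots,y_n\in G$. To each $s\in G$, we associate a bipartite graph on two copies of $\{1,\dots,n\}$. Its edges are the pairs $(i,i')$ such that
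\[
N_q(y_i\,s\,y_{i'}^{-1})\le2T.
\]
We write $\kappa(s)\in\{0,\dots,n\}$ for the largest size of a matching in this graph. It is a Borel function of $s$.

\begin{Lem}[No almost invariant family of polynomial size]\label{lem:iso}
For all $B>0$, there exist $\delta>0$ and integers $J,k_0$ such that the following holds for $k_0\le k\le L$. If $\Delta(q)\ge k^AL$, if $1\le n\le k^B$ and if $N(y_i)\le3kL$ for all $i$, then
\[
\frac1J\sum_{j=1}^J\nu_L^{*j}\big\{s\ \big|\ \kappa(s)\le(1-k^{-1/3})n\big\}\ge\delta.
\]
\end{Lem}

\begin{proof}
Let $b:=5B(1+\#\cB_D)$ and let $\mathcal O$ be given by Proposition~\ref{prop:relators}. The semi-group $\Gamma$ generated by the support of $\nu$ is Zariski dense in $G$, so $\Gamma^m$ meets $\mathcal O$. Choose a compact neighbourhood $O_1\times\dots\times O_m\subset\mathcal O$ of a point of $\Gamma^m$. Each $O_e$ has positive measure for some convolution power of $\nu$. So there are $J$ and $\delta>0$ such that $\frac1J\sum_{j=1}^J\nu_L^{*j}(O_e)\ge\delta$ for all $e$ and all large $L$.

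It is now enough to show that, for $k$ large, the inequality $\kappa\le(1-k^{-1/3})n$ holds on the whole of one of the sets $O_e$. If not, there is $S=(s_1,\dots,s_m)\in O_1\times\dots\times O_m$ with $\kappa(s_e)>(1-k^{-1/3})n$ for all $e$. We view a largest matching for $s_e$ as a partial injection of $\{1,\dots,n\}$. We attach it to the $e$-th letter of $\FF$, and we attach its inverse to the inverse letter. Reading a reduced word $w$ from left to right, we obtain a partial injection $i\mapsto i\cdot w$. It is undefined at no more than $|w|k^{-1/3}n$ points, and where it is defined,
\begin{equation}\label{path}
N_q\big(y_i\,w(S)\,y_{i\cdot w}^{-1}\big)\le2|w|T.
\end{equation}

Let $\ell:=\lfloor k^{1/4}\rfloor$. For $k$ large, $\#\cB_D\,(\ell+D)k^{-1/3}<1$. So for each $w\in\cB_\ell$, we can choose $i$ such that $(i\cdot u)\cdot w$ is defined for all $u\in\cB_D$. We call \emph{colour} of $w$ the list formed by $i$ and by the indices $(i\cdot u)\cdot w$, for $u\in\cB_D$. There are at most $n^{1+\#\cB_D}\le\ell^b$ colours. Let $\cH$ be the set of all $ww'^{-1}$, where $w,w'\in\cB_\ell$ have the same colour. It is symmetric, and $\cB_\ell$ has at most $\ell^b$ elements modulo its normal closure.

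Let $h=ww'^{-1}\in\cH$ and let $i$ be the first entry of the common colour. By \eqref{path},
\[
\forall u\in\cB_D,\quad\big\|y_i\,u(S)\,h(S)\,u(S)^{-1}\,y_i^{-1}\big\|_q\le e^{4(\ell+D)T}.
\]
Given $g\in G$, we apply point \eqref{rel:ad} of Proposition~\ref{prop:relators} to $y_i^{-1}g$. This yields
\[
\|g\,h(S)\,g^{-1}\|_q\le Ce^{2N(g)+6kL+4(\ell+D)T}.
\]
So \eqref{conj-bound} holds with $\theta\le C\ell kL$. Point \eqref{rel:delta} then gives $\Delta(q)\le C(\ell kL+\ell^A)$, where $C$ depends only on $\nu$ and $B$. For $k$ large, this is smaller than $k^AL$, a contradiction.
\end{proof}

\subsection{From isoperimetry to decay}

\begin{proof}[Proof of Theorem \ref{th:return}]
Let $J,\delta$ be given by Lemma~\ref{lem:iso} for the exponent $B+2$. Let $\eta$ be the probability measure obtained from $\frac1J\sum_{j=1}^J\nu_L^{*j}$ by putting the missing mass at the identity. Set $\mu:=\frac12(\delta_{\mathrm{Id}}+\eta)$ and $K:=\lfloor k/J\rfloor$. For $j\le K$, the measure $\mu^{*j}$ is carried by $\{N\le kL\}$.

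Let $q_K$ be obtained from $q$ by Lemma~\ref{lem:flat} with parameter $t$. For $j=K-1,\dots,0$, let $q_j$ be obtained from $q_{j+1}$ with parameter $3T$. For $k$ large, $3KT\le t$, so
\[
\Delta(q_j)\ge2dt-(d-1)(t+3KT)\ge k^AL.
\]
Set $H_j:=\{g\in G\mid N_{q_j}(g)\le T\}$. By Lemma~\ref{lem:flat}, every $g\in G$ with $N(g)\le4kL$ satisfies
\begin{equation}\label{reset}
N_q(g)\le t\ \Longrightarrow\ g\in H_K,\qquad N_{q_{j+1}}(g)\le3T\ \Longrightarrow\ g\in H_j.
\end{equation}

We call $z\in G$ a \emph{centre of level $j$} if $N(z)\le2kL+(K-j)JL$. This bound is at most $3kL$. Let $I_j(n)$ be the supremum of $\mu^{*j}(H_jy_1\cup\dots\cup H_jy_n)$ over all centres $y_1,\dots,y_n$ of level $j$, with $I_j(0)=0$. We claim that for $0\le j\le K$ and $n\ge0$,
\begin{equation}\label{LS}
I_j(n)\le nk^{-B-2}+\rho^j\sqrt n,\qquad\text{where }\rho:=1-\tfrac18\delta k^{-2/3}.
\end{equation}
This is clear if $j=0$, if $n=0$ or if $n>k^{B+2}$.

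Assume \eqref{LS} for some $j<K$ and all $n$. Let $1\le n\le k^{B+2}$, let $y_1,\dots,y_n$ be centres of level $j+1$ and let $Y:=\bigcup_iH_{j+1}y_i$. Then
\[
\mu^{*(j+1)}(Y)=\frac12\int\big(\mu^{*j}(Y\cap Ys^{-1})+\mu^{*j}(Y\cup Ys^{-1})\big)\,d\eta(s).
\]
Fix $s\in G$ with $N(s)\le JL$, and consider its graph for the norm $q_{j+1}$. The points $y_i$ and $y_is^{-1}$ are centres of level $j$. We only need to consider elements $g$ with $N(g)\le kL$. For such a $g$ and any centre $z$, the implications \eqref{reset} apply to $gz^{-1}$. In particular, $g\in H_{j+1}z$ implies $g\in H_jz$.

If $g\in H_{j+1}y_i\cap H_{j+1}y_{i'}s^{-1}$, then $(i,i')$ is an edge, because $y_isy_{i'}^{-1}=(gy_i^{-1})^{-1}(gsy_{i'}^{-1})$. By K\H{o}nig's theorem, some set of $\kappa(s)$ vertices meets all the edges. The corresponding translates of $H_{j+1}$ cover $Y\cap Ys^{-1}$, so
\[
\mu^{*j}(Y\cap Ys^{-1})\le I_j(\kappa(s)).
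\]
If $(i,i')$ is an edge and $g\in H_{j+1}y_{i'}s^{-1}$, then $N_{q_{j+1}}(gy_i^{-1})\le3T$, so $g\in H_jy_i$. To cover the union, we may thus drop the centre $y_{i'}s^{-1}$ for each edge $(i,i')$ of a largest matching. Hence
\[
\mu^{*j}(Y\cup Ys^{-1})\le I_j(2n-\kappa(s)).
\]

Write $\kappa(s)=(1-x(s))n$. For $x\in[0,1]$, we have $\frac12(\sqrt{1-x}+\sqrt{1+x})\le1-x^2/8$. So the induction hypothesis gives
\[
\mu^{*(j+1)}(Y)\le nk^{-B-2}+\rho^j\sqrt n\int\Big(1-\frac{x(s)^2}8\Big)d\eta(s).
\]
By Lemma~\ref{lem:iso}, the integral is at most $\rho$. This proves \eqref{LS}.

It remains to come back to $\nu_L$. We can write $\mu^{*K}=\sum_{i=0}^kw_i\nu_L^{*i}$ with $w_i\ge0$ and $\sum_iw_i\ge1$. So $\nu_L^{*i}\le(k+1)\mu^{*K}$ for some $i\le k$. Decompose $g=g'h$ according to $\nu_L^{*k}=\nu_L^{*i}*\nu_L^{*(k-i)}$. If $N_q(gy^{-1})\le t$, then $g'\in H_Kyh^{-1}$ by \eqref{reset}, and $yh^{-1}$ is a centre of level $K$. Integrating over $h$, we get
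\[
\nu_L^{*k}\{g\mid N_q(gy^{-1})\le t\}\le(k+1)I_K(1)\le(k+1)(k^{-B-2}+\rho^K).
\]
For $k$ large, $\rho^K\le\exp(-\delta k^{1/3}/(16J))$, and the right-hand side is at most $k^{-B}$.
\end{proof}

\section{Small values of the coefficients}\label{sec:small}

\subsection{Decoupling}

Given a Hermitian norm $q$ and $\theta\ge0$, we define
\[
q^*(z):=\sup\{q(Xz)\mid X\in\cA,\ \|X\|\le1\},\qquad Z(q,\theta):=\{z\in E\mid q^*(z)>e^\theta q(z)\}.
\]
If $Z(q,\theta)$ is not empty, then $\Delta(q)\ge\theta$. Let $\mathrm{vol}(q)$ be half the logarithm of the determinant of the Gram matrix of $q$ in the canonical basis.

\begin{Lem}[Merging two translates]\label{lem:merge}
Let $a,a'\in G$ satisfy $N(a),N(a')\le s$, where $s\ge1$, and let $\theta\ge3s$. Set $\tilde q(z):=(q(az)^2+q(a'z)^2)^{1/2}$. Then
\begin{gather}
a^{-1}Z(q,\theta)\cap a'^{-1}Z(q,\theta)\subset Z(\tilde q,\theta-3s),\label{merge-Z}\\
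\mathrm{vol}(\tilde q)\ge\mathrm{vol}(q)+N_q(aa'^{-1})-ds.\label{merge-vol}
\end{gather}
\end{Lem}

\begin{proof}
We have $Xaz=a(a^{-1}Xa)z$, and $a$ normalizes $\cA$. So $q^*(az)\le e^{2s}\tilde q^*(z)$, and likewise for $a'$. If $az$ and $a'z$ lie in $Z(q,\theta)$, we deduce that
\[
\tilde q^*(z)>e^{\theta-2s}\max\{q(az),q(a'z)\}\ge e^{\theta-3s}\tilde q(z).
\]
This is \eqref{merge-Z}.

After exchanging $a$ and $a'$ if needed, $N_q(aa'^{-1})$ is the logarithm of the maximum of $q(az)/q(a'z)$. Take a basis that is orthonormal for $q\circ a'$ and orthogonal for $q\circ a$. Let $\sigma_1,\dots,\sigma_d$ be the lengths of its vectors for $q\circ a$. Then
\[
\mathrm{vol}(\tilde q)-\mathrm{vol}(q\circ a')=\frac12\sum_i\log(1+\sigma_i^2)\ge\log\max_i\sigma_i=N_q(aa'^{-1}).
\]
Finally, $\mathrm{vol}(q\circ a')=\mathrm{vol}(q)+\log|\det a'|\ge\mathrm{vol}(q)-ds$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small}]
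We may assume that $B\ge1$ and $\|f\|=1$. Set
\[
r:=\lceil4d^2M\rceil+1,\qquad k':=\lfloor k/r\rfloor,\qquad\tau:=\frac t{4d},\qquad\theta_i:=t-3ik'L.
\]
For $k$ large, we have $\tau\ge k^AL$ and $\theta_i\ge t/2=2d\tau$ for all $i\le r$.

Assume that the conclusion fails. We construct Hermitian norms $q_0,\dots,q_r$ such that
\[
p_i:=\nu_L^{*(k-ik')}\{g\mid gv\in Z(q_i,\theta_i)\}\ge k^{-3^iB}.
\]
We start with $q_0(z):=(|fz|^2+e^{-2Mt}\|z\|^2)^{1/2}$. Since $q_0^*(z)\ge\Psi(f,z)$ and $q_0(z)\le|fz|+e^{-Mt}\|z\|$, we have $p_0\ge k^{-B}$.

Let $i<r$ and assume that $q_i$ is constructed. Since $p_i>0$, we have $\Delta(q_i)\ge2d\tau$. We apply Theorem~\ref{th:return} with $k'$, $\tau$ and the exponent $3^rB+1$. For $k$ large, it shows that the pairs $(a,a')$ with $N_{q_i}(aa'^{-1})\le\tau$ have mass at most $k^{-3^rB}$ for $\nu_L^{*k'}\otimes\nu_L^{*k'}$. All our measures have mass at most $1$, so the Cauchy--Schwarz inequality gives
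\[
p_i^2\le\iint\nu_L^{*(k-(i+1)k')}\{g\mid agv,\,a'gv\in Z(q_i,\theta_i)\}\,d\nu_L^{*k'}(a)\,d\nu_L^{*k'}(a').
\]
Hence there is a pair with $N(a),N(a')\le k'L$ and $N_{q_i}(aa'^{-1})>\tau$ for which the integrand is at least $p_i^2-k^{-3^rB}\ge k^{-3^{i+1}B}$. Let $q_{i+1}$ be the norm that Lemma~\ref{lem:merge} associates to $q_i$, $a$ and $a'$. By \eqref{merge-Z}, it satisfies the required bound on $p_{i+1}$.

We now estimate $\mathrm{vol}(q_r)$ in two ways. We have $\mathrm{vol}(q_0)\ge-dMt=-4d^2M\tau$. So \eqref{merge-vol} gives
\[
\mathrm{vol}(q_r)\ge(r-4d^2M)\tau-dkL\ge\tau-dkL.
\]
On the other hand $q_r\le2^{r+1}e^{kL}\|\cdot\|$, so $\mathrm{vol}(q_r)\le2dkL$ for $k$ large. Thus $k^AL\le\tau\le3dkL$, which fails for $k$ large. All the conditions imposed on $k$ depend only on $\nu$, $B$ and $M$.
\end{proof}

\subsection{Avoiding the large increments}

Theorem~\ref{th:small} only concerns blocks of factors that are not too large. Near each end of the product there is at most one very large factor, so one of two consecutive blocks avoids it. We will use the following consequence of the fact that $G$ normalizes $\cA$:
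\begin{equation}\label{move}
\forall g\in G,\quad e^{-2N(g)}\Psi(f,gz)\le\Psi(fg,z)\le e^{2N(g)}\Psi(f,gz).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:compare}]
Fix $\eps,M>0$ and $0<\alpha<\min\{\frac14,\frac1{4p(A+1)}\}$. For each $n$, set
\[
k:=\lfloor n^\alpha\rfloor,\qquad L:=n^{3/(4p)},\qquad t:=\eps n^{1/p}.
\]
For $n$ large, we have $k\le L$ and $k^{A+1}L\le t$. By Markov's inequality, $\PP(N(\gamma_0)>L)=O(n^{-3/4})$.

Consider the first $2k$ and the last $2k$ factors of $\og_n$. The probability that two of them satisfy $N>L$ is $O(k^2n^{-3/2})$, which is summable. Moreover $\max_{j<n}N(\gamma_j)=o(n^{1/p})$ almost surely, by the moment assumption. So, almost surely, for $n$ large, at most one of these $4k$ factors satisfies $N>L$, and the sum of $N$ over all of them is $o(t)$.

We split these factors into four blocks of length $k$. Fix $z\in E$. For each block, write $\og_n=abc$, where $b$ is the product of the block. We condition on $a$ and $c$, and apply Theorem~\ref{th:small} to $fa$ and $cz$ with $B=2/\alpha$. By the Borel--Cantelli lemma, almost surely, for $n$ large, every block whose factors all satisfy $N\le L$ is such that
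\begin{equation}\label{block}
\Psi(fa,bcz)\le e^t\big(|f\og_nz|+e^{-Mt}\|fa\|\|bcz\|\big).
\end{equation}

One of the first two blocks satisfies \eqref{block}. For it, $N(a)=o(t)$ and $\|a\|\|bc\|\le e^{2N(a)}\|\og_n\|$. One of the last two blocks also satisfies \eqref{block}. For it, $N(bc)=o(t)$ and $\|a\|\|bc\|\le e^{2N(bc)}\|\og_n\|$. With \eqref{move}, we obtain that almost surely, for $n$ large,
\begin{equation}\label{one-side}
\max\{\Psi(f,\og_nz),\Psi(f\og_n,z)\}\le e^{2t}\big(|f\og_nz|+e^{-Mt}\|\og_n\|\big).
\end{equation}

Let $(Y_j)$ be a basis of $\cA$ made of elements of norm $1$. We use \eqref{one-side} first with the vectors $Y_jv$, then with $v$. Almost surely, for $n$ large,
\begin{align*}
\|\og_n\|_{f,v}\le C\max_j\Psi(f,\og_nY_jv)&\le Ce^{2t}\big(\Psi(f\og_n,v)+e^{-Mt}\|\og_n\|\big)\\
&\le e^{5t}\big(|f\og_nv|+e^{-Mt}\|\og_n\|\big).
\end{align*}
This is the inequality of the theorem for the pair $(5\eps,\eps M)$. We conclude by letting $\eps$ and $M$ run over the positive rationals.
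\end{proof}

\section{Limit theorems for the coefficients}\label{sec:limit}

From now on, $\nu$ has a finite first moment. Then $\|\og_n\|^{1/n}$ is almost surely bounded. So Theorem~\ref{th:compare} for $p=1$ and \eqref{seminorm} imply that
\begin{equation}\label{root}
|f\og_nv|^{1/n}-\|\og_n\|_{f,v}^{1/n}\longrightarrow0\quad\text{almost surely.}
\end{equation}
We are left with the evaluation of $\|\og_n\|_{f,v}$. We call a sequence of invertible matrices $(k_n)$ \emph{tame} if $N(k_n)=o(n)$. Products and inverses of tame sequences are tame. By \eqref{poly}, so are their images under regular maps between algebraic groups. Almost surely, $(\gamma_n)$ is tame.

\subsection{Tracking by the powers of one element}

The next statement is a form of Oseledets' theorem inside $G$. For semisimple groups, this kind of tracking is due to Kaimanovich \cite{Kai}. We give a proof because $G$ is neither reductive nor connected in general.

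\begin{Prop}[Tracking]\label{prop:track}
There exist a maximal torus $\bT\subset G^0$ and a non-random $a\in\bT$, with eigenvalues $e^{\lambda_1},\dots,e^{\lambda_d}$, such that:
\begin{enumerate}
\item\label{track:centralizer} The centralizer $G_a$ of $a$ in $G$ satisfies $G=RG_a$.
\item\label{track:tame} Almost surely, there exist $r\in R$ and a tame sequence $(k_n)$ in $G$ such that $\og_n=ra^nk_n$ for all $n$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $G=U\rtimes\bM$, with $U$ unipotent and $\bM$ reductive \cite{Mos}. Let $\bT$ be a maximal torus of $\bM^0$, hence of $G^0$. Its centralizer $Q$ in $G^0$ is a Cartan subgroup. It maps onto a Cartan subgroup of $G^0/R$, which is the whole of this nilpotent group. Thus
\begin{equation}\label{cartan}
G^0=RQ.
\end{equation}

\emph{The reductive part.} Tameness does not depend on the Hermitian product. So we may assume that $\bM$ is stable under taking adjoints. Let $l_n$ be the projection of $\gamma_n$ to $\bM$. By Oseledets' theorem in the form given in \cite{Rue}, the matrices $(\overline l_n\overline l_n^{\,*})^{1/2n}$ converge almost surely to a positive matrix $\Lambda=\Lambda(\gamma)$ with non-random eigenvalues. Moreover $\|\overline l_n^{\,*}z\|^{1/n}\to\beta$ for every eigenvector $z$ of $\Lambda$ with eigenvalue $\beta$. Hence $\Lambda^{-n}\overline l_n$ has norm at most $e^{o(n)}$. Its determinant has modulus $e^{o(n)}$, so it is a tame sequence. An algebraic group contains the real powers of its positive elements, so $\Lambda\in\bM^0$.

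\emph{The conjugacy class of $\Lambda$ is not random.} The element $\Lambda$ is conjugate in $\bM^0$ to an element of $\bT$. Only finitely many elements of $\bT$ have prescribed eigenvalues. So the $\bM^0$-conjugacy class $[\Lambda]$ belongs to a finite set, on which $\bM$ acts by conjugation.

Let $\gamma'=(\gamma_{n+1})_{n\ge0}$ and $\Lambda':=l_0\Lambda(\gamma')l_0^{-1}$. By the previous step, $(\Lambda^{-n}\Lambda'^n)$ is almost surely tame. So, in any algebraic representation of $\bM^0$, the singular values of $\Lambda^n$ and $\Lambda'^n$ agree up to factors $e^{o(n)}$. Hence the eigenvalues of $\Lambda$ and $\Lambda'$ in that representation have the same moduli. These eigenvalues are positive, because the weights of $\bT$ in $E$ generate its group of characters. So all characters of representations of $\bM^0$ agree on $\Lambda$ and $\Lambda'$. They separate the semisimple conjugacy classes of a connected reductive group. Therefore $[\Lambda(\gamma)]=l_0\cdot[\Lambda(\gamma')]$.

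It follows that the law of $[\Lambda]$ is stationary. On a finite set, a stationary measure is invariant under almost every $l_0$, by the maximum principle. So the conditional law of $[\Lambda]$ given $\gamma_0,\dots,\gamma_{n-1}$ is equal to its law, for every $n$. Since $[\Lambda]$ is a function of $\gamma$, it is almost surely equal to a constant $[a]$, with $a\in\bT$. The stabilizer of $[a]$ in $\bM$ is an algebraic subgroup that contains almost every $l_0$, so it is $\bM$. This gives $G=G^0G_a$. Since $Q\subset G_a$, point \eqref{track:centralizer} follows from \eqref{cartan}.

\emph{The unipotent part.} Let $U=U_0\supset U_1\supset\cdots$ be the derived series of $U$, and fix a typical realization of $\gamma$. We prove by induction on $i$ that
\[
\og_n=z_n\alpha^nk_n,
\]
with $z_n\in U_i$, with $\alpha$ conjugate to $a$ in $G^0$, and with $(k_n)$ tame in $G$. For $i=0$, we take $\alpha=\Lambda$.

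Assume this for some $i$. Since $\gamma_n=\og_n^{-1}\og_{n+1}$, the sequence
\[
\alpha^{-n}z_n^{-1}z_{n+1}\alpha^n=k_n\gamma_nk_{n+1}^{-1}\alpha^{-1}
\]
is tame. The quotient $U_i/U_{i+1}$ is a vector space, on which conjugation by $\alpha$ is diagonalizable. Let $x_n$ be a coordinate of the class of $z_n$ in an eigenbasis, and let $\beta$ be the corresponding eigenvalue. By \eqref{poly}, $|x_{n+1}-x_n|\le|\beta|^ne^{o(n)}$. Set $x:=\lim x_n$ if $|\beta|<1$, and $x:=0$ otherwise. In both cases, $|x_n-x|\le|\beta|^ne^{o(n)}$.

The exponential map provides a polynomial section of $U_i\to U_i/U_{i+1}$. Lifting the coordinates $x$ and $\beta^{-n}(x_n-x)$, we find $z\in U_i$ and a tame sequence $(e_n)$ in $U_i$ such that $z_n=z'_n\,z\,\alpha^ne_n\alpha^{-n}$, with $z'_n\in U_{i+1}$. Then $\og_n=z'_n(z\alpha z^{-1})^n(ze_nk_n)$, which completes the induction.

For $i$ large, $U_i$ is trivial and $\og_n=\alpha^nk_n$. By \eqref{cartan}, $\alpha=rar^{-1}$ for some $r\in R$. This proves point \eqref{track:tame}. Comparing the singular values of $\og_n$ and of $a^n$ identifies the eigenvalues of $a$.
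\end{proof}

\begin{Lem}[A regular section]\label{lem:section}
There exist an algebraic morphism $\sigma_0:\pi(\bT)\to\bT$ and a regular map $\sigma:G/R\to G_a$, both sections of $\pi$, such that $\sigma(\tau x)=\sigma_0(\tau)\sigma(x)$ for all $\tau\in\pi(\bT)$ and $x\in G/R$.
\end{Lem}

\begin{proof}
We have $Q=\bT\times Q_u$, with $Q_u$ unipotent. By \eqref{cartan}, $G^0/R=\pi(\bT)\times\pi(Q_u)$.

Since $R$ is normal, $\bT$ contains a maximal torus $\bT_R$ of $R$. The group $\bT\cap R$ consists of semisimple elements of the centralizer of $\bT_R$ in the connected group $R$. This centralizer is the product of $\bT_R$ with a unipotent group, so $\bT\cap R=\bT_R$. A surjective morphism of tori with connected kernel splits, which gives $\sigma_0$.

A linear section between the Lie algebras gives, through the exponential maps, a regular section $\sigma_1$ of $Q_u\to\pi(Q_u)$. By Proposition~\ref{prop:track}, we can choose representatives $g_i\in G_a$ of the components of $G$. We set $\sigma(\tau u\,\pi(g_i)):=\sigma_0(\tau)\sigma_1(u)g_i$, for $\tau\in\pi(\bT)$ and $u\in\pi(Q_u)$.
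\end{proof}

\subsection{Proof of the main results}

Write $\og_n=ra^nk_n$ as in Proposition~\ref{prop:track}, and set $c_n:=\sigma(\pi(k_n))\in G_a$. The sequence $(c_n)$ is tame, and $(c_n^{-1}k_n)$ is a tame sequence in $R$. By \eqref{seminorm}, each of $\|\og_n\|_{f,v}$ and $\|a^nc_n\|_{f,v}$ is at most $e^{o(n)}$ times the other. So \eqref{root} becomes
\begin{equation}\label{final}
|f\og_nv|^{1/n}-\|a^nc_n\|_{f,v}^{1/n}\longrightarrow0\quad\text{almost surely.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:growth}]
Let $b:=a\,\sigma_0(\pi(a))^{-1}$, which belongs to $\bT\cap R$. Since $\pi(k_n)=\pi(a)^{-n}\pi(\og_n)$, Lemma~\ref{lem:section} gives
\[
a^nc_n=b^n\sigma(\pi(\og_n)).
\]
The element $b$ is diagonalizable and preserves $f\cA$. Choose a basis $(f_i)$ of $f\cA$ such that $f_ib=\zeta_if_i$, with $\zeta_i\in\CC^\times$, and a basis $(v_j)$ of $\cA v$. The semi-norms $\|g\|_{f,v}$ and $\max_{i,j}|f_igv_j|$ have the same kernel in $\End(E)$, so they are equivalent. Hence $\|a^nc_n\|_{f,v}$ is within a constant factor of
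\[
\max_{i,j}|\zeta_i|^n\,|\phi_{i,j}(\pi(\og_n))|,\qquad\text{where }\phi_{i,j}(x):=f_i\,\sigma(x)\,v_j.
\]
The functions $\phi_{i,j}$ are regular on $G/R$. Neither they nor the numbers $|\zeta_i|$ are random. We conclude with \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lln}]
Case \eqref{lln:perfect} follows from Corollary~\ref{cor:rate}, so we consider case \eqref{lln:simple}. We replace $E$ by $E_{f,v}$. Then $Gv$ spans $E$, the set $fG$ spans $E^*$, and $\lambda_{f,v}=\lambda_1$. If $\dim E=1$, the result is the classical law of large numbers. Otherwise, $\lambda_1>\lambda_2$.

Let $\Pi$ be the spectral projection of $a$ for the eigenvalue $e^{\lambda_1}$. It has rank one. So for each $c\in G_a$, there is a scalar $\chi(c)$ such that $c\Pi=\Pi c=\chi(c)\Pi$. It is an eigenvalue of $c$, so $|\log|\chi(c)||\le N(c)$. Since $(c_n)$ is tame,
\[
a^nc_n=e^{n\lambda_1}\chi(c_n)\Pi+O\big(e^{n\lambda_2+o(n)}\big),\qquad|\chi(c_n)|=e^{o(n)}.
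\]
We claim that $\|\Pi\|_{f,v}>0$. Otherwise, $fr\Pi r'v=0$ for all $r,r'\in R$. Since $G=RG_a=G_aR$, this gives $fg\Pi g'v=0$ for all $g,g'\in G$. Then $\Pi=0$, which is absurd.

Therefore $\|a^nc_n\|_{f,v}^{1/n}\to e^{\lambda_1}$ almost surely. By \eqref{final}, $|f\og_nv|^{1/n}$ has the same limit.
\end{proof}

\begin{thebibliography}{XGL21}

\bibitem[Aou13]{Aou} R.~Aoun. Transience of algebraic varieties in linear groups and application to generic Zariski density. \emph{Ann. Inst. Fourier} 63, 2013. arXiv:1103.0944.

\bibitem[AG20]{AG} R.~Aoun and Y.~Guivarc'h. Random matrix products when the top Lyapunov exponent is simple. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem[BM26]{BM} P.~G. Barrientos and D.~Malicet. Limit theorems for random matrix products with a simple top Lyapunov exponent. arXiv:2610.12678, 2026.

\bibitem[BB25]{BB} O.~Becker and E.~Breuillard. Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks. arXiv:2512.15364, 2025.

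\bibitem[BQ16]{BQ} Y.~Benoist and J.-F. Quint. Central limit theorem for linear groups. \emph{Ann. Probab.} 44, 2016.

\bibitem[BdS16]{BdS} Y.~Benoist and N.~de Saxc\'e. A spectral gap theorem in simple Lie groups. \emph{Invent. Math.} 205, 2016.

\bibitem[Bor91]{Bor} A.~Borel. \emph{Linear algebraic groups}. Second edition, Springer, 1991.

\bibitem[BS64]{BS} A.~Borel and J.-P. Serre. Th\'eor\`emes de finitude en cohomologie galoisienne. \emph{Comment. Math. Helv.} 39, 1964.

\bibitem[Bre11]{Bre} E.~Breuillard. Heights on $\SL_2$ and free subgroups. In \emph{Geometry, rigidity, and group actions}, University of Chicago Press, 2011.

\bibitem[BGT12]{BGT} E.~Breuillard, B.~Green and T.~Tao. The structure of approximate groups. \emph{Publ. Math. IH\'ES} 116, 2012.

\bibitem[CTV06]{CTV} K.~Costello, T.~Tao and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135, 2006.

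\bibitem[FK60]{FK} H.~Furstenberg and H.~Kesten. Products of random matrices. \emph{Ann. Math. Statist.} 31, 1960.

\bibitem[FK83]{FKi} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46, 1983.

\bibitem[GR85]{GR} Y.~Guivarc'h and A.~Raugi. Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence. \emph{Z. Wahrsch. Verw. Gebiete} 69, 1985.

\bibitem[HdS22]{HS} W.~He and N.~de Saxc\'e. Linear random walks on the torus. \emph{Duke Math. J.} 171, 2022.

\bibitem[Kai89]{Kai} V.~A. Kaimanovich. Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups. \emph{J. Soviet Math.} 47, 1989.

\bibitem[KPS01]{KPS} T.~Krick, L.~M. Pardo and M.~Sombra. Sharp estimates for the arithmetic Nullstellensatz. \emph{Duke Math. J.} 109, 2001.

\bibitem[LS90]{LS} L.~Lov\'asz and M.~Simonovits. The mixing rate of Markov chains, an isoperimetric inequality, and computing the volume. In \emph{31st Annual Symposium on Foundations of Computer Science}, 1990.

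\bibitem[Mos56]{Mos} G.~D. Mostow. Fully reducible subgroups of algebraic groups. \emph{Amer. J. Math.} 78, 1956.

\bibitem[P\'en24]{Pen} A.~P\'eneau. Limit theorems for a strongly irreducible product of independent random matrices under optimal moment assumptions. arXiv:2402.05751, 2024.

\bibitem[Rue79]{Rue} D.~Ruelle. Ergodic theory of differentiable dynamical systems. \emph{Publ. Math. IH\'ES} 50, 1979.

\bibitem[ST18]{ST} F.~M. Schneider and A.~Thom. On F{\o}lner sets in topological groups. \emph{Compos. Math.} 154, 2018.

\bibitem[XGL21]{XGL} H.~Xiao, I.~Grama and Q.~Liu. Limit theorems for the coefficients of random walks on the general linear group. arXiv:2111.10569, 2021.

\end{thebibliography}

\end{document}
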